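\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ls}[1]{\left|#1\right|}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

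\begin{document}

\title[Noether--Lefschetz numbers and semi-Fano $3$-folds]
{Noether--Lefschetz numbers and \\ the torsion of semi-Fano $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integral cohomology of a smooth semi-Fano $3$-fold with base point free
anticanonical system is torsion-free. This answers, for these $3$-folds, a question left open by
Corti, Haskins, Nordstr\"om and Pacini. For Fano $3$-folds with free anticanonical system, it gives
a proof that does not rely on the Iskovskikh--Mori--Mukai classification.

We blow up the base curve of an anticanonical pencil and consider the Noether--Lefschetz numbers
of the resulting K3 fibration. A torsion class produces a modular form whose transform under
$\tau\mapsto-1/\tau$ has nonnegative coefficients. We prove a sharp inequality for such forms,
and it allows fewer singular fibres than the Euler number requires.
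\end{abstract}

\maketitle

\section{Introduction}

A \emph{weak Fano} $3$-fold is a smooth complex projective $3$-fold $Y$ with $-K_Y$ nef and big.
It is \emph{semi-Fano} if the morphism onto its anticanonical model contracts no divisor to a
point. Smooth Fano $3$-folds are semi-Fano, and so are the projective small resolutions of nodal
ones. The class was singled out by Corti, Haskins, Nordstr\"om and Pacini \cite{CHNP1}. By blowing
up the smooth base curve of an anticanonical pencil and removing a fibre, they obtain asymptotically
cylindrical Calabi--Yau $3$-folds, from which they construct compact manifolds with holonomy $G_2$
in \cite{CHNP2}. There are hundreds of thousands of families of semi-Fano $3$-folds, and no
classification is available.
\medskip

Since $Y$ is simply connected, all the torsion in its cohomology is determined by
$\Tors H^3(Y,\ZZ)$, which is the Brauer group of $Y$. This is the birational invariant of Artin and
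Mumford \cite{AM}, who found it to be nonzero on the blow-up of a quartic double solid at its $10$
nodes. For smooth Fano $3$-folds it vanishes, as one sees by going through the $105$ families
(\emph{cf}.~the introduction of \cite{OR}). On the other hand, Ottem and Rennemo \cite{OR} have
constructed Fano manifolds with $H^3=\ZZ/2$ in every even dimension $\geq4$. Thus the vanishing
fails if either nodes or higher dimensions are allowed. Whether it holds for semi-Fano $3$-folds
was left open in \cite[\S1 and \S5]{CHNP1}, where it is also shown that there is no other possible
source of torsion in the associated Calabi--Yau $3$-folds.

In this article we prove the vanishing whenever $\ls{-K_Y}$ is base point free. The next theorem
collects Corollary~\ref{cor: semi-Fano} and Theorem~\ref{thm: fibration}.

\begin{theorem}\label{thm: main}
\textup{(1)} If $Y$ is a semi-Fano $3$-fold and $\ls{-K_Y}$ is base point free, then
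$H^*(Y,\ZZ)$ is torsion-free.

\textup{(2)} Let $Z$ be a smooth projective $3$-fold and let $f\colon Z\to\PP^1$ be a morphism all
of whose fibres are K3 surfaces with at most Du Val singularities. Let $22-d$ be the rank of the
restriction map from $H^2(Z,\ZZ)$ to the cohomology of a smooth fibre. Assume that the very general
fibre has Picard number $22-d$ and that $\ell=\deg f_*\omega_{Z/\PP^1}$ is positive. If
$H^3(Z,\ZZ)$ has nonzero torsion, then
\[
b_3(Z)\leq 2d(\ell-1).
\]
\end{theorem}

The hypothesis on $\ls{-K_Y}$ is what is needed to have an anticanonical pencil with smooth base
curve. By the theorem of Jahnke and Radloff \cite{JR}, it fails only if the anticanonical model is
of one of four explicit types. We do not treat those, nor the weak Fano $3$-folds that are not
semi-Fano, because in these cases a general pencil may have members which are not Du Val.
For $\ell=2$ the $3$-fold $Z$ in (2) is Calabi--Yau, and the conclusion reads
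$h^{1,1}+h^{2,1}\leq22$.
\medskip

Let us describe the idea of the proof. The vanishing cycles of $f$ span a lattice $V$ of rank $d$
in the K3 lattice, and the torsion of $Z$ is the quotient $T/V$, where $T$ is the saturation of
$V$. By the theorem of Kudla--Millson and Borcherds \cite{KuM,Bo}, the numbers of fibres on which a
vector in a given coset $\gamma$ of $V$ becomes algebraic are the coefficients of a modular form
$\Phi_\gamma$ of weight $d/2$. Suppose that $t\in T/V$ is not zero. As $Z$ is smooth and
projective, a root in the coset $t$ never becomes algebraic. Hence
\[
\Phi_t-\Phi_0=\ell-cq+\cdots,
\]
where $c$ is at least the sum of the Milnor numbers of the singular fibres, which is $2d+b_3(Z)$.
The transform of $\Phi_t-\Phi_0$ under $\tau\mapsto-1/\tau$ has nonnegative coefficients. We show
that this alone forces $c\leq2d\ell$, the extremal series being
$\big(\sum(-1)^nq^{n^2}\big)^d=1-2dq+\cdots$.

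Automorphic forms were used to count special fibres in families of K3 surfaces by Borcherds,
Katzarkov, Pantev and Shepherd-Barron \cite{BKPS}, and our Noether--Lefschetz series are those of
Maulik and Pandharipande \cite{MP} (see also \cite{KMPS}). The inequality is a linear programming
bound in the sense of Cohn and Elkies \cite{CE}. Its proof uses Viazovska's device of a contour
integral that produces a squared sine \cite{Vi}, in the form given to it by Maz\'a\v{c} and by
Hartman, Maz\'a\v{c} and Rastelli \cite{Ma,HMR}. The kernel needed here is elementary, and its
positivity can be checked by hand.
\medskip

There are three more sections. In Section~\ref{sec: construction} we study the singular
anticanonical divisors of a general deformation of $Y$ and construct the fibration $Z\to\PP^1$.
In Section~\ref{sec: inequality}, which involves no geometry, we prove the inequality.
In Section~\ref{sec: NL} we apply it to the Noether--Lefschetz series of $Z$ and deduce
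Theorem~\ref{thm: main}.

\section{The construction of $Z$}\label{sec: construction}

Throughout this section $Y$ is a semi-Fano $3$-fold with $\ls{-K_Y}$ base point free.

\begin{notation}
Write $-K_Y^3=2g-2$, so that $g\geq2$ and $\ls{-K_Y}\cong\PP^{g+1}$. The anticanonical morphism
factors as
\[
Y\stackrel{\pi}{\longrightarrow}X\stackrel{\varphi}{\longrightarrow}W\subset\PP^{g+1},
\]
where $X$ is a Fano $3$-fold with canonical Gorenstein singularities, $\pi$ is crepant with fibres
of dimension $\leq1$, and $\varphi$ is finite and surjective. A general $S\in\ls{-K_Y}$ is a smooth
K3 surface. We denote by $N$ the image of $H^2(Y,\ZZ)$ in $H^2(S,\ZZ)$. We say that \emph{almost
all} members of a linear system have a property if those that do not are contained in a closed
subset of codimension $\geq2$.
\end{notation}

\begin{lemma}\label{lemma: general}
After replacing $Y$ by a small deformation, we may assume that the very general
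$S\in\ls{-K_Y}$ has Picard number $\rk N$.
\end{lemma}

\begin{proof}
Since $H^1(-K_Y)=0$, the anticanonical morphism deforms with $Y$. Hence our assumptions are
preserved by small deformations. By \cite[\S6]{CHNP1}, which extends a theorem of Beauville
\cite{Be}, the pair $(Y,S)$ has a smooth deformation space, and the period map from it to the
period domain of $N^\perp$ is a submersion. (Smoothness comes from $H^2(T_Y)=0$. The image of
$H^1(T_Y(-\log S))$ in $H^1(T_S)\cong H^{1,1}(S)$ is the kernel of the Gysin map to
$H^2(T_Y(-S))\cong H^{2,2}(Y)$.) Thus, in a very general deformation of the pair, the surface has
Picard number $\rk N$. The same then holds for the very general member of its linear system.
\end{proof}

From now on we assume that $Y$ is as in Lemma~\ref{lemma: general}. This does not change its
diffeomorphism type.

\begin{lemma}\label{lemma: Sing X}
The singularities of $X$ are compound Du Val (cDV), and every irreducible curve
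$\Gamma\subset\Sing X$ has $-K_X\cdot\Gamma=1$.
\end{lemma}

\begin{proof}
All crepant divisors over $X$ lie on the smooth $3$-fold $Y$, so none of them is centred at a
point. The first assertion follows by Reid's theorem, \emph{cf}.~\cite[Theorem~5.35]{KM}.
Let $E\subset Y$ be a prime divisor with $\pi(E)=\Gamma$. If $-K_X\cdot\Gamma\geq2$, a very general
$S$ contains two distinct general fibres $C_1,C_2$ of $E\to\Gamma$. They are disjoint and have
negative square on $S$, and they are numerically equivalent on $Y$. Then $C_1-C_2$ is a nonzero
element of $\Pic S$ orthogonal to $N$, contradicting Lemma~\ref{lemma: general}.
\end{proof}

We shall use the following description of $\varphi$, \emph{cf}.~\cite[Theorems~1.5 and~2.12]{PCS}.
If $\varphi$ is not an isomorphism, then it is a double cover of a variety $W$ of minimal degree,
and one of the following holds:
\begin{enumerate}
\item[(a)] $W=\PP^3$;
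\item[(b)] $W$ is the cone over the Veronese surface and $X$ is a sextic in $\PP(1^3,2,3)$;
\item[(c)] $W$ is a quadric and $X$ is its double cover branched on a quartic section;
\item[(d)] $W$ is the image of a scroll $\FF=\FF(d_1,d_2,d_3)$, where $d_1\geq d_2\geq d_3\geq0$
and $e=\sum d_i\geq3$. There is a crepant birational morphism $X'\to X$, where $X'$ is a normal
double cover of $\FF$ branched on a divisor $\Delta\sim4M-2(e-2)L$.
\end{enumerate}
Here $M$ is the tautological class and $L$ is a fibre of $\FF\to\PP^1$.

\begin{prop}\label{prop: Du Val}
Almost all members of $\ls{-K_Y}$ are normal, with at most Du Val singularities.
\end{prop}

\begin{proof}
Call a surface \emph{good} at a point if it is smooth or Du Val there. By inversion of adjunction
\cite[Theorem~5.50]{KM}, a member $D\in\ls{-K_X}$ is good if and only if the pair $(X,D)$ is plt.
Suppose that $D$ does not contain the image of any exceptional divisor of a given crepant
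modification. Then $D$ is good if and only if its pull-back is good. A given curve is contained
only in a subsystem of codimension $\geq2$. Hence it suffices to prove the statement for
$\ls{-K_X}$. We consider in turn the different types of points of $X$.
\medskip

\noindent
\emph{Smooth points of $X$ over smooth points of $W$.}
Let $U\subset\PP^{g+1}$ be a smooth irreducible locally closed subvariety, and let
$U'\subsetneq U$ be closed. Then almost all hyperplane sections of $U$ have only nondegenerate
double points, none of them on $U'$. Indeed the conormal variety of $U$, if not empty, is
irreducible of dimension $g$, and its projection to the dual space is unramified exactly at the
nondegenerate tangencies, \emph{cf}.~\cite{Ka}. If $\varphi$ is an isomorphism, we apply this to
the smooth locus of $W$. Otherwise $X$ is given over this locus by a local equation $w^2=\beta$.
We then apply it to the smooth locus of $W$, with $U'=(\beta=0)$, and to the components of the
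smooth locus of $(\beta=0)$. In both cases, almost all members have at most nodes at the points
in question.
\medskip

\noindent
\emph{General points of the curves in $\Sing X$.}
There is a finite set $\Xi\subset\Sing X$ such that, at each point of $\Sing X\setminus\Xi$, the
germ of $X$ is the product of a Du Val singularity and a disc \cite[Corollary~1.14]{Re}. By
Lemma~\ref{lemma: Sing X}, a member that contains no curve of $\Sing X$ is transverse to these
discs. It is therefore good along $\Sing X\setminus\Xi$.
\medskip

\noindent
\emph{Points $P\in\Xi$, when $\varphi$ is an isomorphism or $W$ is smooth at $\varphi(P)$.}
We need the general member through $P$ to be good at $P$. If $\varphi$ is an isomorphism, this is
the cDV property. Otherwise $X$ is given by $w^2=\beta(x,y,z)$ with $\beta\in(x,y,z)^2$. The ideals
$(x,y,z)$ and $(x,y,z,w)$ then have the same integral closure, hence the same pull-back to a log
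resolution. Their general elements thus define pairs with the same discrepancies on this
resolution, and we conclude again by the cDV property.
\medskip

\noindent
There remain the points over the vertex of $W$, when $\varphi$ has degree $2$ and $W$ is a cone.
In case (b) write $X=(w^2=\beta(x_0,x_1,x_2,y))$. The monomial $y^3$ occurs in $\beta$. Otherwise
the germ of $X$ over the vertex would be the quotient of $(w^2=\beta(x,1))\subset\CC^4$ by $\pm1$,
which has embedding dimension $9$ and is not cDV. Hence the only point over the vertex is a smooth
point of $X$, with local coordinates $x_iy/w$. The members through it are given by the quadratic
forms in the $x_i$, and the general one has a node.
\medskip

\noindent
In case (c) the singular quadric $W$ is the image of a scroll $\FF$ with $e=2$, and
$X'=X\times_W\FF$ has the properties listed in (d). (It could fail to be normal only if the vertex
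were a line and the quartic lay in the square of its ideal. In that case $X$ would have embedding
dimension $5$.) We may thus treat (c) and (d) together, with $d_3=0$ and $e\geq2$. The locus of
$\FF$ over the vertex is the union of the sections $\sigma$ with $M\cdot\sigma=0$. There is one such
section if $d_2>0$, and they sweep out a surface $\FF'\cong\PP^1\times\PP^1$ if $d_2=0$. The divisor
$\Delta$ is not singular along any of them. Otherwise $X'$ would be singular along a contracted
curve, and there would be a crepant divisor centred at a point of $X$.

A surface $\Sigma\in\ls M$ is smooth unless it contains a fibre, so almost all $\Sigma$ are smooth.
We claim that, for almost all $\Sigma$, no $\sigma$ is a multiple component of $\Delta_{|\Sigma}$.
If $\Delta$ contains finitely many $\sigma$, this holds because containing $\sigma$ and being
tangent to $\Delta$ at a fixed general point of $\sigma$ are two independent conditions. If it
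contains infinitely many, then $\FF'\subset\Delta$. In that case $\Delta$ coincides with $\FF'$ near
the generic point of each $\sigma$, and a smooth $\Sigma$ is transverse to $\FF'$. This proves the
claim. By the previous steps, the double cover of almost every $\Sigma$ is good away from the
vertex. Therefore $\Delta_{|\Sigma}$ is a reduced curve for almost all $\Sigma$.

If such a $\Sigma$ meets $\sigma$, then it contains $\sigma$, and on $\Sigma$ we have
$\sigma^2=-e$ and $\Delta\cdot\sigma=4-2e\leq0$. So either $\Delta$ is disjoint from $\sigma$, or
$\Delta_{|\Sigma}=\sigma+\Delta'$ with $\Delta'\cdot\sigma=4-e\leq2$. In the latter case, a singular
point of $\Delta_{|\Sigma}$ on $\sigma$ is either a double point or a triple point with at least two
distinct tangents. These are simple curve singularities, so the double cover of $\Sigma$ is good.
\end{proof}

\begin{df}\label{def: admissible}
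We call a morphism $f\colon Z\to\PP^1$ from a smooth projective $3$-fold \emph{admissible} if:
\begin{enumerate}
\item all fibres are K3 surfaces with at most Du Val singularities;
\item $\ell=\deg f_*\omega_{Z/\PP^1}>0$;
\item the Picard number of the very general fibre $S$ equals the rank of the restriction map
$H^2(Z,\ZZ)\to H^2(S,\ZZ)$.
\end{enumerate}
\end{df}

\begin{corollary}\label{cor: Z}
Let $Z$ be the blow-up of $Y$ along the base curve of a very general pencil in $\ls{-K_Y}$. Then
$Z\to\PP^1$ is admissible, with $\ell=1$, and $H^3(Z,\ZZ)\cong H^3(Y,\ZZ)\oplus\ZZ^{2g}$.
\end{corollary}

\begin{proof}
The base curve is smooth and connected of genus $g$, which gives the formula for $H^3$. The fibres
are isomorphic to the members of the pencil, so (1) follows from Proposition~\ref{prop: Du Val} and
adjunction. They are anticanonical in $Z$, so $\ell=1$. The exceptional divisor restricts to
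$-K_{Y|S}\in N$, so (3) follows from Lemma~\ref{lemma: general}.
\end{proof}

\section{An inequality for $q$-series}\label{sec: inequality}

Let $\tau$ vary in the upper half-plane, and set
\[
q=e^{2\pi i\tau},\qquad w=-1/\tau,\qquad Q^\nu=e^{\pi i\nu w}\quad(\nu\in\CC).
\]
Consider the nowhere vanishing functions
\[
\theta(\tau)=\sum_{n\in\ZZ}(-1)^nq^{n^2},\qquad
\psi(Q)=\sum_{n\geq0}Q^{n(n+1)/2}=\prod_{n\geq1}(1+Q^n)(1-Q^{2n}).
\]
They are related by Jacobi's formula
\begin{equation}\label{eq: Jacobi}
\theta(-1/w)=(2w/i)^{1/2}\,Q^{1/8}\psi(Q).
\end{equation}
Our aim is Theorem~\ref{thm: inequality}, which says that the powers of $\theta$ solve an extremal
problem. To prove it we construct a linear functional that is nonnegative on the functions
\[
H_\nu=Q^\nu\psi(Q)^{-21},\qquad\nu>-21/8.
\]

\begin{notation}\label{not: z}
Let $z=\lambda(2\tau)=1-\lambda(w/2)$, where $\lambda$ is Legendre's modular function. We use the
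following classical facts. The function $z$ maps the domain
$\{\ls{\Re w}<2,\ \ls{w\pm1}>1\}$ biholomorphically onto
$\Omega=\CC\setminus\big((-\infty,0]\cup[1,\infty)\big)$, so we may regard $w$ and $H_\nu$ as
functions on $\Omega$. The function $q=z/16+\cdots$ extends holomorphically to
$\CC\setminus[1,\infty)$. For $0<x<1$ the number $w(x)$ is purely imaginary, and the identity
$\lambda(\sigma\pm1)=\lambda(\sigma)/(\lambda(\sigma)-1)$ gives $w(1/x\pm i0)=w(x)\mp2$. Hence
\begin{equation}\label{eq: boundary H}
H_\nu(1/x\pm i0)=e^{\mp2\pi i\nu}H_\nu(x).
\end{equation}
Finally,
\begin{equation}\label{eq: u}
u:=\frac{(1-z)^2}{4z}=64\,Q\,\Pi,\qquad\text{where}\quad\Pi=\prod_{n\geq1}(1+Q^n)^{24}.
\end{equation}
\end{notation}

\begin{remark}\label{rmk: bounded}
Put $\epsilon=w$ when $z\to0$ along $(0,1)$, and $\epsilon=w\pm2$ when $z\to\infty$ in the upper,
respectively lower, half-plane. In each case $Q=e^{\pi i\epsilon}$, $\epsilon\to0$ and
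$\arg\epsilon\to\pi/2$. By (\ref{eq: Jacobi}) we get $\ls{\psi(Q)}\sim\ls{2\epsilon}^{-1/2}$.
Consequently, in these limits, $H_\nu$ is bounded, locally uniformly in $\nu\in\CC$, and
$\psi(\ls Q)/\ls{\psi(Q)}\to1$.
\end{remark}

For $z\notin[0,\infty)$ let $\zeta=\sqrt{-z}$, with $\Re\zeta>0$. Define
\begin{align*}
k(z)&=\frac2\pi\cdot\frac{1-z}{z^2}\Big((1+z)\arctan\frac1\zeta+\zeta\Big),\\
r(x)&=\frac{1-x}{x^2}\Big((1+x)\artanh\sqrt x-\sqrt x\Big)\qquad(0<x<1).
\end{align*}
The function $r$ is positive, and it is $O(x^{-1/2})$ at $0$. Expanding the arctangent, and using
$\arctan(1/\zeta)=\pi/2-\arctan\zeta$, we find
\begin{equation}\label{eq: growth k}
k=z^{-2}+O(\ls z^{-1/2})\ \text{ at }0,\qquad k=O(\ls z^{-3/2})\ \text{ at }\infty.
\end{equation}
At $z=1$ we have $k=O\big(\ls{(1-z)\log(1-z)}\big)$. On the two sides of the cut
$\zeta=\mp i\sqrt z$, so for $0<x<1$ we have
\begin{equation}\label{eq: boundary k}
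k(x\pm i0)=\frac{1-x^2}{x^2}\pm\frac{2i}\pi\,r(x),\qquad
k(1/x\pm i0)=\mp\frac{2i}\pi\,x^2r(x).
\end{equation}

\begin{df}
For a holomorphic function $H$ on $\Omega$, bounded on $(0,\frac12]$ and near $\infty$, set
\[
\LL(H)=\frac1{2\pi i}\int_{\frac12-i\infty}^{\frac12+i\infty}k(z)H(z)\,dz
+\frac2{\pi^2}\int_0^{\frac12}r(x)H(x)\,dx.
\]
\end{df}

\begin{lemma}\label{lemma: contour}
\textup{(1)} If $G$ is holomorphic on $\CC\setminus[1,\infty)$ and bounded near $\infty$, then
$\LL(G)=G'(0)$.

\textup{(2)} The function $\nu\mapsto\LL(H_\nu)$ is entire, and for $\Re\nu>-1$
\begin{equation}\label{eq: sine}
\LL(H_\nu)=\frac4{\pi^2}\sin^2(\pi\nu)\int_0^1r(x)H_\nu(x)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
For (1), apply Cauchy's theorem to $kG$ on the half-plane $\Re z<\frac12$, slit along $[0,\frac12]$
and with a small disc around $0$ removed. By (\ref{eq: boundary k}), the slit contributes
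$\frac{4i}\pi\int_0^{1/2}rG\,dx$. By (\ref{eq: growth k}), the circle contributes $-2\pi iG'(0)$ in
the limit, and there is no contribution from infinity.

In (2), the function is entire by Remark~\ref{rmk: bounded}. By (\ref{eq: u}) we have
$H_\nu=O(\ls{1-z}^{2\Re\nu})$ at $z=1$. Thus, if $\Re\nu>-1$, we may rotate the two halves of the
vertical line onto the two sides of $[\frac12,\infty)$. Using (\ref{eq: boundary k}) we get
\[
\LL(H_\nu)=\frac1{\pi^2}\int_0^1r(x)\big(2H_\nu(x)-H_\nu(1/x+i0)-H_\nu(1/x-i0)\big)\,dx,
\]
and (\ref{eq: boundary H}) gives the result.
\end{proof}

\begin{prop}\label{prop: positivity}
$\LL(H_\nu)\geq0$ for every real $\nu>-21/8$.
\end{prop}

\begin{proof}
For $\nu>-1$ this is clear from (\ref{eq: sine}). For smaller $\nu$ we continue the integral
analytically, beginning with the pure powers of $u$. For $0<x<1$ let
$v=(1+u)^{-1/2}=2\sqrt x/(1+x)$ and $p=\artanh v-v$. Then $r\,dx=-2p\,du$ and
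$dp/du=-\frac12u^{-1}(1+u)^{-3/2}$. Integrating by parts, we obtain, for $-1<\Re\nu<\frac12$,
\[
J(\nu):=\int_0^1r\,u^\nu\,dx=\frac1{\nu+1}\int_0^\infty\frac{u^\nu\,du}{(1+u)^{3/2}}
=\frac{2\,\Gamma(\nu+1)\Gamma(\frac12-\nu)}{\sqrt\pi\,(\nu+1)}.
\]
We use the last expression to extend $J$ meromorphically. It is positive on $(-2,-1)$, and
\begin{equation}\label{eq: recursion}
\frac{J(\nu+1)}{J(\nu)}=-\frac{(\nu+1)^2}{(\nu+2)(\nu+\frac12)}.
\end{equation}

Put $a=-\nu-\frac78$. By (\ref{eq: u}) we have $H_\nu=(u/64)^\nu h$, where
\[
h=\Pi^{-\nu}\psi^{-21}=1+\tfrac38a\,u+O(u^2).
\]
Hence $\LL(H_\nu)=4\pi^{-2}\,64^{-\nu}\sin^2(\pi\nu)\,I(\nu)$, where $I(\nu)$ is the meromorphic
continuation of $\int_0^1r\,u^\nu h\,dx$. It is given by
\begin{align}
I(\nu)&=J(\nu)+\int_0^1r\,u^\nu(h-1)\,dx,\label{eq: first}\\
I(\nu)&=J(\nu)+\tfrac38a\,J(\nu+1)+\int_0^1r\,u^\nu\big(h-1-\tfrac38a\,u\big)\,dx,
\label{eq: second}
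\end{align}
for $-2<\Re\nu<\frac12$ and for $-3<\Re\nu<-\frac12$, respectively. By continuity, it suffices to
show that $I$ is positive on $(-2,-1)$ and on $(-\frac{21}8,-2)$. On the interval of integration
we have $0<Q<1$. The product formula for $\psi$ gives $\psi^{24}\leq\Pi$, and therefore
$h\geq\Pi^a$.
\medskip

\noindent
If $-2<\nu<-1$, then $a>0$. Thus $h\geq1$, and (\ref{eq: first}) gives $I(\nu)\geq J(\nu)>0$.
\medskip

\noindent
Suppose now that $\nu=-2-y$ with $0<y<\frac58$, so that $a=y+\frac98>1$. We have
$\Pi^{-1}\leq(1+Q)^{-24}\leq1-24Q+300Q^2$. Multiplying by $\Pi$, and using $Q\leq Q\Pi=u/64$, we get
$\Pi-1\geq\frac38u-\frac{75}{1024}u^2$. By Bernoulli's inequality,
\[
h\geq1+a(\Pi-1)\geq1+\tfrac38a\,u-\tfrac{75}{1024}a\,u^2.
\]
Since $-1<\nu+2<0$, it follows from (\ref{eq: second}) that
\[
I(\nu)\geq J(\nu)+\tfrac38a\,J(\nu+1)-\tfrac{75}{1024}a\,J(\nu+2).
\]
Here $J(\nu+1)>0$, and by (\ref{eq: recursion})
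\[
\frac{J(\nu)}{J(\nu+1)}=-\frac{y(y+\frac32)}{(1+y)^2},\qquad
\frac{J(\nu+2)}{J(\nu+1)}=\frac{y^2}{(1-y)(y+\frac12)}<1.
\]
As $\frac38-\frac{75}{1024}>\frac3{10}$, we deduce that
\[
\frac{I(\nu)}{J(\nu+1)}>\frac3{10}\Big(y+\frac98\Big)-\frac{y(y+\frac32)}{(1+y)^2}
=\frac{24y^3-5y^2-42y+27}{80(1+y)^2}.
\]
The numerator is decreasing on $[0,\frac58]$, and its value at $\frac58$ is $\frac{149}{32}$.
Hence $I(\nu)>0$.
\end{proof}

\begin{theorem}\label{thm: inequality}
Let $d\leq21$ be a positive integer, and let $F(\tau)=\sum_{n\geq0}a_nq^n$ be holomorphic on the
upper half-plane. Suppose that there is an everywhere convergent expansion
\[
F(-1/w)=(w/i)^{d/2}\sum_mb_m\,e^{2\pi imw},
\]
where $m$ runs through a discrete set of positive real numbers and all $b_m\geq0$. Then
$a_1+2d\,a_0\geq0$. Equality holds for $F=\theta^d$.
\end{theorem}

\begin{proof}
By (\ref{eq: Jacobi}), the series $F\theta^{21-d}$ satisfies the hypothesis with $d=21$, and it has
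the same value of $a_1+2d\,a_0$. So we may assume that $d=21$. The function $G=F/\theta^{21}$ is
holomorphic in $q$, hence it is holomorphic in $z$ on $\CC\setminus[1,\infty)$, and
$16\,G'(0)=a_1+42a_0$. By (\ref{eq: Jacobi}), on $\Omega$ we have
\[
G=\sum_m\beta_mH_{2m-21/8},\qquad\beta_m=2^{-21/2}b_m\geq0.
\]
The sum of the absolute values of the terms at $w$ equals
$\big(\psi(\ls Q)/\ls{\psi(Q)}\big)^{21}$ times the value of $G$ at $i\Im w$. This value tends to
$a_0$ as $\Im w\to0$. By Remark~\ref{rmk: bounded}, that sum is thus bounded on $(0,\frac12]$ and
near $z=\infty$. Hence Lemma~\ref{lemma: contour}(1) applies to $G$, and by dominated convergence we
may apply $\LL$ term by term. Proposition~\ref{prop: positivity} gives
\[
G'(0)=\sum_m\beta_m\,\LL(H_{2m-21/8})\geq0.\qedhere
\]
\end{proof}

\section{The Noether--Lefschetz series of $Z$}\label{sec: NL}

In this section $f\colon Z\to\PP^1$ is any admissible fibration,
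\emph{cf}.~Definition~\ref{def: admissible}. For the standard facts on vanishing cycles and on
simple singularities we refer to \cite{AGV}.

\begin{notation}
Fix a smooth fibre $S$ and put $\Lambda=H^2(S,\ZZ)=H_2(S,\ZZ)$. Let $N\subset\Lambda$ be the image
of $H^2(Z,\ZZ)$, let $T=N^\perp$, and let $d=\rk T$. Let $V\subset\Lambda$ be the subgroup generated
by the vanishing cycles of $f$. For a singular point $P$ of a fibre, let $\mu_P$ be its Milnor
number, and put $\mu=\sum_P\mu_P$.
\end{notation}

Since $R^1f_*\OO_Z=0$ and $R^2f_*\OO_Z=\OO(-\ell)$, we have $H^2(\OO_Z)=0$. Thus $N$ consists of
algebraic classes, and it contains an ample class. By the Hodge index theorem, $T$ is an even
lattice of signature $(2,d-2)$, and $d\leq21$.

\begin{lemma}\label{lemma: topology}
The lattice $V$ has finite index in $T$, and $T/V\cong\Tors H^3(Z,\ZZ)$. Moreover
$b_2(Z)=23-d$ and $\mu=2d+b_3(Z)$.
\end{lemma}

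\begin{proof}
Let $S'$ be another smooth fibre. As $f$ has isolated critical points, $Z\setminus S'$ has the
homotopy type of $S$ with $3$-cells attached along vanishing cycles that generate $V$. It is
therefore simply connected, with $H_2=\Lambda/V$. Since $H_j(Z,Z\setminus S')\cong H_{j-2}(S')$, we
get an exact sequence
\[
0\to\Lambda/V\to H_2(Z,\ZZ)\to\ZZ\to0.
\]
An element of $\Lambda$ has torsion image in $H_2(Z,\ZZ)$ if and only if it is orthogonal to $N$.
Hence $T/V=\Tors H_2(Z,\ZZ)\cong\Tors H^3(Z,\ZZ)$, and $b_2(Z)=23-d$. The Euler number of $Z$ equals
$2+2b_2(Z)-b_3(Z)$. Computed from the fibration it equals $48-\mu$, and the last formula follows.
\end{proof}

The monodromy preserves $V$ and acts trivially on $T/V$. The Milnor lattice of $P$ is a root
lattice with $h_P\mu_P$ roots, where $h_P$ is its Coxeter number. The monodromy around a singular
fibre is the product of Coxeter elements of the Milnor lattices of its singular points. It has
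finite order, and its restriction to the Milnor lattice of $P$ has order $h_P$.

Let $A=V^*/V$, and let $\mathcal D$ be the connected period domain of $V$ containing the period of
$S$. Choose a torsion-free subgroup $\Gamma\subset O(V)$ of finite index that preserves
$\mathcal D$ and acts trivially on $A$. Let $B\to\PP^1$ be a finite Galois cover, of degree $n$,
over which the monodromy lies in $\Gamma$. All the local monodromies on $B$ are trivial. Hence,
locally over $B$, the family has a simultaneous minimal resolution \cite{Br}, and the period map
extends to a morphism $B\to\Gamma\backslash\mathcal D$. The resolution is crepant, so the
tautological line bundle pulls back to the pull-back of $f_*\omega_{Z/\PP^1}$, which has degree
$n\ell$. In particular the period map is not constant, and $d\geq3$.

\begin{df}
Let $\omega$ denote a local generator of $f_*\omega_{Z/\PP^1}$. For $\gamma\in A$ and $m>0$ set
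\[
c_\gamma(m)=\frac1n\sum_{b\in B}\ \sum_{\substack{x\in V+\gamma\\ x^2=-2m}}\ord_b(\omega\cdot x),
\qquad
\Phi_\gamma(\tau)=-\ell\,\delta_{\gamma,0}+\sum_{m>0}c_\gamma(m)\,q^m.
\]
\end{df}

By condition (3) of Definition~\ref{def: admissible}, none of the functions $\omega\cdot x$ vanishes
identically. Thus $n\,c_\gamma(m)$ is the degree on $B$ of the Heegner divisor of index
$(m,\gamma)$, and $c_\gamma(m)\geq0$. Note that $x$ and $-x$ are counted separately. With this
normalization, a Lefschetz pencil of quartic surfaces has $\Phi_0=-1+108q+\cdots$, as in \cite{MP}.

We use the following theorem of Kudla--Millson \cite{KuM} and Borcherds \cite[Theorem~4.5]{Bo}, with
the complement of McGraw \cite{McG}; see \cite[\S4]{MP} for this formulation. The vector
$(\Phi_\gamma)_{\gamma\in A}$ is a holomorphic modular form of weight $d/2$ for the dual of the Weil
representation of $V$. As $V$ has signature $(2,d-2)$, the factor of automorphy for
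$w\mapsto-1/w$ is $w^{d/2}e^{\pi i(4-d)/4}=-(w/i)^{d/2}$. Explicitly,
\begin{equation}\label{eq: modularity}
\Phi_\gamma(-1/w)=-\frac{(w/i)^{d/2}}{\sqrt{\ls A}}
\sum_{\delta\in A}e^{2\pi i\,\gamma\cdot\delta}\,\Phi_\delta(w).
\end{equation}

\begin{lemma}\label{lemma: roots}
We have $c_0(1)\geq\mu$. If $t\in T/V\subset A$ is not zero, then $c_t(1)=0$.
\end{lemma}

\begin{proof}
Let $P$ be a singular point of a fibre, let $s$ be a coordinate on $\PP^1$ centred at $f(P)$, and
let $e$ be the ramification index of $B$ over this point. Let $x$ be a root of the Milnor lattice of
$P$. On the resolved fibre $x$ is a combination of exceptional curves, so $\omega\cdot x$ vanishes
at $s=0$. As $x$ is fixed by the $h_P$-th power of the local monodromy, $\omega\cdot x$ is a
holomorphic function of $s^{1/h_P}$. Hence its order is at least $e/h_P$ at each of the $n/e$ points
of $B$ over $f(P)$. The $h_P\mu_P$ roots therefore contribute at least $\mu_P$ to $c_0(1)$.
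Summing over $P$ gives the first assertion.

Now let $x\in T$ satisfy $x^2=-2$, and suppose that $\omega\cdot x$ vanishes at $b\in B$. Then $x$
is an algebraic class on the minimal resolution of the fibre over $b$, and $\pm x$ is effective by
Riemann--Roch. It is orthogonal to the pull-back of an ample class of $Z$, so it is supported on the
exceptional curves. Their classes span the Milnor lattices of that fibre. Hence $x\in V$, which
proves the second assertion.
\end{proof}

\begin{theorem}\label{thm: fibration}
If $f\colon Z\to\PP^1$ is admissible and $H^3(Z,\ZZ)$ has nonzero torsion, then
$b_3(Z)\leq2d(\ell-1)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lemma: topology} there is a nonzero $t\in T/V$. Since $T$ is even, only integral
powers of $q$ occur in $F=\Phi_t-\Phi_0$. By Lemma~\ref{lemma: roots},
\[
F=\ell-c_0(1)\,q+\cdots.
\]
From (\ref{eq: modularity}) and $\Phi_\delta=\Phi_{-\delta}$ we get
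\[
F(-1/w)=\frac{(w/i)^{d/2}}{\sqrt{\ls A}}
\sum_{\delta\in A}\big(1-\cos(2\pi\,t\cdot\delta)\big)\,\Phi_\delta(w).
\]
The term $\delta=0$ vanishes. Every other $\Phi_\delta$ has nonnegative coefficients and no constant
term. As $d\leq21$, Theorem~\ref{thm: inequality} applies and gives $c_0(1)\leq2d\ell$. By
Lemmas~\ref{lemma: topology} and~\ref{lemma: roots},
\[
2d+b_3(Z)=\mu\leq c_0(1)\leq2d\ell.\qedhere
\]
\end{proof}

\begin{remark}
The Artin--Mumford double solid shows where the smoothness of $Z$ is used. There $d=21$ and
$\ell=1$. A general anticanonical pencil has $60$ members which are singular at a smooth point of
the $3$-fold. It also has $10$ members through its nodes, and each of these contributes $2$ to
$c_t(1)$. The inequality of Theorem~\ref{thm: inequality} then reads $60-20\leq42$.
\end{remark}

\begin{corollary}\label{cor: semi-Fano}
If $Y$ is a semi-Fano $3$-fold and $\ls{-K_Y}$ is base point free, then $H^*(Y,\ZZ)$ is
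torsion-free.
\end{corollary}

\begin{proof}
Deform $Y$ as in Lemma~\ref{lemma: general}, and let $Z$ be as in Corollary~\ref{cor: Z}. Then
$\ell=1$ and $b_3(Z)\geq2g>0$. By Theorem~\ref{thm: fibration}, $H^3(Z,\ZZ)$ is torsion-free, and
hence so is $H^3(Y,\ZZ)$. The $3$-fold $Y$ is simply connected, because $Z$ is. The statement for
the remaining groups follows from Poincar\'e duality and the universal coefficient theorem.
\end{proof}

\end{document}
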